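\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\Ran}{\mathrm{Ran}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The Hawking effect for fermions in a collapse without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We prove the Hawking effect for charged Dirac fields of any mass on asymptotically flat space-times which converge at late times to a subextremal Kerr-Newman black hole. Neither symmetry nor a rate of convergence is assumed, and the collapse may radiate. The star is either transparent or a mirror with an arbitrary smooth local elliptic boundary condition that conserves charge. Every initial state which looks like the vacuum at short distances and at infinity converges to the Unruh state, on both sides of the event horizon. The proof combines a blue-shift estimate that is uniform in time, a high energy adiabatic theorem for the moving mirror, and a propagation estimate across the radiation zone.

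\section{Introduction}

Hawking \cite{Haw} predicted in 1975 that a black hole formed by collapse emits thermal radiation. Fredenhagen and Haag \cite{FH} traced the effect to the short distance singularity of the state at the horizon. Complete proofs were first given by Bachelot \cite{Ba1,Ba2}, for a spherical star which reflects the field. Melnyk \cite{Me} allowed thermal initial states, Drouot \cite{Dr} obtained a rate of convergence on Schwarzschild-de Sitter space-time, and Alford \cite{Al} treated charged scalar fields in spherical collapse.

For rotating black holes the reference result is the theorem of H\"afner \cite{Ha}, which rests on the scattering theory of H\"afner-Nicolas \cite{HN} and Daud\'e \cite{Da}. In that theorem the metric outside the star is exactly the Kerr-Newman metric, the star is an axisymmetric mirror with an MIT boundary condition, and the initial state is the vacuum. There is also an asymptotic condition which prescribes the advanced time at which each latitude of the star reaches the horizon. Its role is to keep the angular frequencies of the reflected wave bounded \cite[\S2.1]{Ha}. The limit is the Unruh state. For massless fermions on Kerr space-time this state was later continued across the horizon and shown to be Hadamard by G\'erard, H\"afner and Wrochna \cite{GHW} and by H\"afner and Klein \cite{HK}.

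One expects the same limit for every collapse. Gralla, Mizuno and Salamat \cite{GMS} recently gave a derivation of this universality, at a physical level of rigour, for a massless scalar field on an exactly Schwarzschild exterior. Alves \cite{Alv} studied scalar fields on spherically symmetric Vaidya space-times under decay hypotheses.

The purpose of this paper is to prove universality for Dirac fields and rotating charged black holes. Let $H$ be the Dirac hamiltonian of the exterior of the final black hole and $P^-$ its past asymptotic velocity. The projections $\one_{\R^+}(P^-)$ and $\one_{\R^-}(P^-)$ select the solutions coming from the horizon and from infinity. For a test function $\Phi$, let $S\Phi$ be the solution that it generates on the Kerr-Newman space-time, and put $\Phi^T(t,x)=\Phi(t-T,x)$. The hypotheses of the following theorem are stated in Sections \ref{s:model}--\ref{s:quantum}.

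\begin{theorem}[Hawking effect]\label{t:intro}
Suppose that the space-time satisfies (A1)--(A3), that the boundary condition, if there is a boundary, satisfies (B), and that the initial state $\omega_{col}$ satisfies (S1), (S2) with occupation number $n_\infty$ at infinity. If $\Phi_1,\Phi_2$ are supported outside the horizon, then
\begin{align}
\lim_{T\to\infty}\omega_{col}\big(\Psi_{col}^*(\Phi_1^T)\Psi_{col}(\Phi_2^T)\big)
&=\big\langle (1+e^{-\sigma(H+\eta)})^{-1}\one_{\R^+}(P^-)S\Phi_1,S\Phi_2\big\rangle\nonumber\\
&\quad+\big\langle n_\infty(H)\one_{\R^-}(P^-)S\Phi_1,S\Phi_2\big\rangle,\label{e:intro}
\end{align}
where $\sigma=2\pi/\kappa_+$ and $\eta=(qQr_++aD_\varphi)/(r_+^2+a^2)$.
\end{theorem}

For the vacuum $n_\infty=\one_{\R^+}$, and (\ref{e:intro}) is the formula of \cite{Ha}. The following points are new.
\begin{enumerate}
\item The star has no symmetry, and there is no condition on when its points reach the horizon. The field may be reflected any number of times, also tangentially.
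\item The metric and the potential only have to converge to those of Kerr-Newman, at no particular rate. Outgoing radiation and loss of mass are allowed.
\item The limit does not depend on the boundary condition, within the class (B), and is the same for a transparent star. This independence is mentioned as an expectation in \cite[\S2.1]{Ha}, where it is proved for the chiral angle.
\item The initial state need not be the vacuum, and need not be quasi-free. If it is the vacuum at infinity, all its $n$-point functions converge.
\item The convergence extends to observables on and behind the horizon.
\end{enumerate}
The last two points are part of Theorem \ref{t:main}.

In one respect our hypotheses are stronger. We take the star to be smooth through the horizon. H\"afner needs only finitely many derivative bounds there, and his surfaces may have conical points on the axis. Such surfaces are not covered here. Conversely, his asymptotic condition makes the star reach the horizon at advanced time $\mathrm{const}-a\sin\theta$, so for $a\neq0$ it excludes all stars that are smooth through the horizon. We do not treat bosons. For extremal black holes universality is false in general (Remark \ref{r:extremal}).

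\medskip\noindent{\bf Notations.} The signature is $(+,-,-,-)$, $D=-i\partial$, and scalar products are linear in the first argument. We write $\{p,b\}=\partial_\xi p\cdot\partial_xb-\partial_xp\cdot\partial_\xi b$, and $b^w$ is the Weyl quantization of $b$ on $\R^3$. We use the standard pseudodifferential calculus, including the sharp G\aa rding inequality for systems \cite[Ch.~XVIII]{Ho}. Given a projection $\pi$, a matrix $e$ is called \emph{off-diagonal} if $\pi e\pi=(1-\pi)e(1-\pi)=0$. Derivatives of $\pi$ and commutators with $\pi$ are off-diagonal. Section numbers of \cite{Ha} refer to the arXiv version.

\section{Strategy of the proof and organization of the article}

\subsection{The analytic problem}
Let $\cC$ be the two-point operator of the state at $t=0$. We have to find the limit of $\langle\cC\psi_T,\psi_T\rangle$, where $\psi_T$ is the value at $t=0$ of the solution generated by $\Phi^T$. In \cite{Ha} this vector is computed up to a small error. That is out of reach here, because without a rate of convergence the wave accumulates uncontrolled phases and dilations. We follow only two quantities: the sign of the frequency near the horizon, and the energy near infinity.

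\subsection{Strategy of the proof}
We go backwards in time from $T$ to $0$.
\begin{enumerate}
\item On $[T-s,T]$, with $s$ large and fixed, the evolution tends to that of Kerr-Newman. The solution splits into a far part and two high frequency parts at the horizon, one of each sign. The norms of these two parts give the Fermi-Dirac factor.
\item On $[t_1,T-s]$, with $t_1$ fixed, the two high frequency parts keep their signs. Their frequency doubles in bounded time, so the errors in Egorov's theorem form a geometric series. Only open conditions on the metric are used, which is why no rate is needed.
\item On $[0,t_1]$ the signs survive the collapse. This follows from an operator identity, with no study of reflected rays.
\item The far part keeps its energy. It crosses the radiation zone transversally, in a time which is short compared with $T$.
\end{enumerate}
The splitting in the first step goes back to \cite{FH}, and the semiclassical view of the blue shift is that of \cite{Dr}. The second step uses the radial point structure of horizons, as in \cite{Va}. Without a boundary, the compactness behind the third step is due to B\"ar and Strohmaier \cite{BS}; see \cite{DR} for an abstract setting. We obtain it by solving a commutator equation as in adiabatic theory \cite{ASY}. The fourth step uses propagation observables in the manner of Sigal-Soffer and Graf, see \cite{DG}.

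\subsection{Organization of the article}
Sections \ref{s:model}--\ref{s:quantum} describe the model and state the main theorem. The four steps are carried out in Sections \ref{s:scat}--\ref{s:far} and are put together in Section \ref{s:proof}.

\section{The model of the collapsing star}\label{s:model}

\subsection{The Kerr-Newman metric}
Let $a^2+Q^2<M^2$, $\Delta=r^2-2Mr+a^2+Q^2=(r-r_+)(r-r_-)$ and $\rho^2=r^2+a^2\cos^2\theta$. If $q$ is the charge of the field, we put
\[
\kappa=\kappa_+=\frac{r_+-r_-}{2(r_+^2+a^2)},\qquad \Omega=\frac{a}{r_+^2+a^2},\qquad \eta_0=\frac{qQr_+}{r_+^2+a^2}.
\]
Block $I$ is the region $r>r_+$. It has Boyer-Lindquist coordinates $(t_b,r,\theta,\varphi_b)$, potential $A_b=-Qr\rho^{-2}(dt_b-a\sin^2\theta\,d\varphi_b)$, and Regge-Wheeler coordinate $r_*$, with $dr_*=(r^2+a^2)\Delta^{-1}dr$.

Fix any $r_-<r_0<r_+<r_1$ and a cut-off $0\le\chi_1(r)\le1$ which equals $1$ near and below $r_+$ and vanishes for $r\ge r_1$. Define
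\begin{equation}\label{e:coord}
dt=dt_b+\chi_1\Big(\frac{r^2+a^2}{\Delta}-1\Big)dr,\quad d\varphi=d\varphi_b+\chi_1\frac a\Delta dr,\quad A_{KN}=A_b-\chi_1\frac{Qr}{\Delta}dr,
\end{equation}
with $t=t_b$ and $\varphi=\varphi_b$ for $r\ge r_1$. Thus $t\le t_b$. The metric $g_{KN}$ and the potential $A_{KN}$ are stationary and extend smoothly to $r>r_-$, and the level sets of $t$ are spacelike. We write $x=r\omega\in\R^3$, $\omega\in S^2$, and $\cM_{BH}=\R_t\times\{r>r_0\}$. Where $\chi_1=1$, a covector $k=\tau dt+\xi$ satisfies
\begin{equation}\label{e:dual}
-\rho^2g_{KN}^{-1}(k,k)=\Delta(\xi_r-\tau)^2+2\big((r^2+a^2)\tau+a\xi_\varphi\big)(\xi_r-\tau)+\xi_\theta^2+\Big(a\tau\sin\theta+\frac{\xi_\varphi}{\sin\theta}\Big)^2 .
\end{equation}

\subsection{Precise assumptions}
Let $O\subset\R^3$ be a smooth open set with $\overline O\subset\{r<r_0\}$, and put $\Sigma=\R^3\setminus O$. The star is a mirror if $O\neq\emptyset$ and is transparent if $O=\emptyset$. On $\cM_{col}=[0,\infty)\times\Sigma$ we are given a smooth lorentzian metric $g$ and a smooth real one-form $A$. Let $g_\infty$ be the Minkowski metric, and let $\partial$ denote any derivative in $(t,x)$.
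\begin{itemize}
\item[(A1)] The level sets of $t$ are spacelike, and $\partial_t$ is timelike on $\{0\}\times\Sigma$ and on $[0,\infty)\times\partial\Sigma$.
\item[(A2)] As $T\to\infty$, $(g,A)(T+\cdot,\cdot)\to(g_{KN},A_{KN})$ in $C^\infty_{loc}(\cM_{BH})$.
\item[(A3)] There is $\delta\in(0,1]$ such that for large $r$, all $t\geq 0$ and every $\epsilon>0$,
\[
|g-g_\infty|+|\partial g|+|A|\le\frac Cr,\qquad |\partial g|+|\partial^2g|+|\partial A|\le\frac{C_\epsilon}{r^{1+\delta}}\quad\text{if }|t-r|\ge\epsilon r .
\]
\end{itemize}
No field equation is imposed. Condition (A3) allows radiative terms $r^{-1}N(t-r,\omega)$, with $N$ bounded and $N',N''=O(\langle t-r\rangle^{-\delta})$. The coordinates move with the star, so $r$ has its Kerr-Newman meaning only at late times and far away.

\begin{remark}[A mirror in the exact Kerr-Newman metric]\label{r:mirror}
Let $\{r=z(t,\omega)\}$, $0\le t\le t_*+1$, be any smooth timelike hypersurface of the Kerr-Newman space-time. Suppose that it starts from rest (to infinite order), outside the ergosphere and in $r>r_1$, and that $r_-<z<r'<r_0$ for $t\ge t_*$. The region outside it fits our assumptions as follows.

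Choose $\vartheta$ with $\vartheta(t')=t'$ for $t'\le t_*$, $0<\vartheta'\le1$ and $\vartheta<t_*+1$. Choose a nondecreasing $\chi(r)$ equal to $0$ for $r\le r'$ and to $1$ for $r\ge r_0$. The hypersurfaces $\{t=\chi t'+(1-\chi)\vartheta(t')\}$ are spacelike, because $dt$ and $-dr$ lie in the same timelike cone for $r_-<r<r_+$. Take $t'$ as the time. Transport the coordinates of $\{t'=t_*\}$ along a vector field $Y$ with $Yt'=1$, which is timelike and tangent along the mirror, and equals $\partial_t$ for large $r$, on $\{t'\ge t_*,\,r\ge r_0\}$, and to infinite order at $t'=0$. Then (A1)--(A3) hold, and the initial slice is the Boyer-Lindquist slice used in \cite{Ha}.
\end{remark}

\section{Classical Dirac fields}\label{s:classical}

\subsection{The Dirac equation on $\cM_{col}$}
We use the frame formed by the unit normal to the slices and by the image of the cartesian frame under the inverse square root of the induced metric. Spinors are multiplied by the fourth root of the determinant of that metric. The Dirac equation with mass $m\ge0$ and charge $q$ becomes
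\[
\partial_t\psi=iH(t)\psi,\qquad H(t)=\frac12\sum_{j=1}^3(h^jD_j+D_jh^j)+h^0,
\]
on $L^2(\Sigma)=L^2(\Sigma,dx;\C^4)$, with hermitian matrices $h^j,h^0$. The principal symbol is
\[
h(\xi)=\sum_j h^j\xi_j=p_+\pi_++p_-\pi_- .
\]
Here $p_-<p_+$ are the two values of $\tau$ for which $\tau dt+\xi$ is null, and $\pi_\pm(t,x,\xi)$ are orthogonal projections of rank two. Where $\partial_t$ is timelike, $p_-<0<p_+$.

Let $H_\infty=h_\infty(D)$, $h_\infty(\xi)=\alpha\cdot\xi+m\beta$, be the free Dirac operator. By (A3), for large $r$ we have $H(t)=H_\infty+V$ with $V=\sum v^jD_j+v^0$ symmetric, and $v=(v^0,\dots,v^3)$ satisfies
\begin{equation}\label{e:V}
|v|\le C/r,\qquad |\partial v|\le C_\epsilon r^{-1-\delta}\quad\text{if }|t-r|\ge\epsilon r .
\end{equation}

On $\partial\Sigma$ we require $\psi(t,x)\in\cB(t,x)$, where:
\begin{itemize}
\item[(B)] $\cB(t,x)\subset\C^4$ is a smooth family of planes on which the normal component of the Dirac current vanishes, and $(H(t),\cB(t))$ satisfies the Shapiro-Lopatinski ellipticity condition for every $t$.
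\end{itemize}
By elliptic regularity \cite[Ch.~XX]{Ho}, $H(0)$ is then selfadjoint on $\mathcal D=\{u\in H^1(\Sigma);\ u|_{\partial\Sigma}\in\cB(0)\}$.

The MIT condition $ie^{i\nu\gamma^5}\gamma(\mathcal N)\psi=\psi$, with $\mathcal N$ the unit normal, satisfies (B) for any smooth real function $\nu$. The vanishing of the current is shown in \cite[\S4.5]{Ha}. For ellipticity, note that a decaying solution of the model problem has a boundary value $u$ with $\gamma(k'+\mu\mathcal N)u=0$, where $k'\perp\mathcal N$ is spacelike and $\mu\ne0$. So $u$ is an eigenvector of the invertible matrix $\gamma(\mathcal N)\gamma(k')$. This matrix anticommutes with $ie^{i\nu\gamma^5}\gamma(\mathcal N)$, so the boundary condition forces $u=0$.

Since no current crosses the boundary, the usual energy inequality gives finite speed of propagation. To study compactly supported solutions on a bounded interval $[0,t_1]$, we may therefore interpolate $(g,A)$ with its value at $t=0$ outside a large ball, making it independent of $t$ for large $r$.

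\begin{lemma}\label{l:straight}
After this modification there are unitary operators $\cU(t)$, $0\le t\le t_1$, equal to the identity outside a compact set and with $\cU(0)=1$, such that the mixed problem becomes $\partial_t(\cU\psi)=i\tilde H(t)\cU\psi$, where:

(i) $\tilde H(t)$ is selfadjoint on $\mathcal D$, it is smooth in $t$ as an operator from $\mathcal D$ to $L^2(\Sigma)$, and $\tilde H(0)-H(0)$ is bounded;

(ii) $\cU^{-1}\tilde H\cU$ is a differential operator with principal symbol $\hat p_+\pi_++\hat p_-\pi_-$, where $\hat p_-<0<\hat p_+$.
\end{lemma}
\begin{proof}
The subset of $[0,t_1]\times\Sigma$ where $\partial_t$ is not timelike is compact, and avoids $t=0$ and the boundary. A convex combination of $\partial_t$ and the normal field gives a timelike field $\partial_t+Z$, where $Z$ is tangent to the slices, has compact support, and vanishes near $t=0$ and near the boundary. Let $\cU_1(t)$ be the pull-back of half-densities by the flow of $Z$. It adds $Z\cdot\xi$ to the principal symbol. The new eigenvalues $\hat p_\pm=p_\pm+Z\cdot\xi$ are the values of the null covectors $p_\pm dt+\xi$ on $\partial_t+Z$, so $\pm\hat p_\pm>0$.

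Next let $P(t,x)$ be the orthogonal projection on $\cB(t,x)$, extended to a collar, and $\chi$ a cut-off in the collar. The solution of $\dot G=\chi[\dot P,P]G$, $G(0)=1$, is unitary and maps $\cB(0,x)$ onto $\cB(t,x)$. Take $\cU=G^{-1}\cU_1$. Then $\tilde H(t)$ is symmetric and elliptic, with the fixed elliptic boundary condition $\cB(0)$, and (i), (ii) follow.
\end{proof}

By Kato's theorem \cite[Theorem 5.4.8]{Pa} and density we obtain a unitary propagator $U(t,t')$ on $L^2(\Sigma)$, mapping data at time $t'$ to the solution at time $t$.

\subsection{The Dirac equation on $\cM_{BH}$}
Let $H_{KN}$ be the differential operator $H(t)$ for $(g_{KN},A_{KN})$. It satisfies (\ref{e:V}) with $\delta=1$ and without the restriction on $|t-r|$. The hypersurface $r=r_0$ is spacelike. Hence the backward evolution $U_{KN}(t,t')$, $t\le t'$, is isometric on $L^2(\{r>r_0\})$ and preserves compactness of supports.

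For $\Phi\in C_0^\infty(\cM_{BH};\C^4)$, let $S\Phi$ be the solution on $\cM_{BH}$ which equals $\int U_{KN}(t,t')\Phi(t')dt'$ for $t$ below the support of $\Phi$.

Let $\cH$ be the Hilbert space of solutions of finite charge on block $I$, identified with their data on $\{t_b=0\}$. Time translations act by $e^{itH}$, with $H$ selfadjoint. Let $j_t:\cH\to L^2(\{r>r_+\})$ be the restriction to a level set of $t$. Its values are extended by zero when necessary. The current is causal and conserved, so $\|j_t\|\le1$. Moreover
\begin{equation}\label{e:j}
\|j_{-s}f\|\to\|f\|\quad(s\to\infty),\qquad j_{-s}f=e^{-isH}f\ \text{ on }r\ge r_1 .
\end{equation}
Indeed, if $f$ has compactly supported data, its support meets $\{t=-s\}$ in a compact subset of block $I$ for large $s$, and no charge is lost. Conservation of the current also shows that the restriction $(S\Phi)_I$ of $S\Phi$ to block $I$ belongs to $\cH$. For $\Phi$ supported in block $I$ we omit the subscript. For $\Phi$ supported in $r>r_1$ this is the map $S$ of \cite{Ha}.

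\subsection{Scattering results}
Let $\varsigma^2=(r^2+a^2)^2-a^2\Delta\sin^2\theta$. As in \cite[\S4.4.1]{Ha} we use on block $I$ the null tetrad
\[
L,N=\frac{\varsigma}{\rho\sqrt{2\Delta}}\Big(\partial_{t_b}+\frac{a(2Mr-Q^2)}{\varsigma^2}\partial_{\varphi_b}\Big)\pm\frac{\sqrt\Delta}{\rho\sqrt2}\,\partial_r,\qquad
\mathsf M=\frac1{\rho\sqrt2}\Big(\partial_\theta+\frac{i\rho^2}{\varsigma\sin\theta}\partial_{\varphi_b}\Big),
\]
and the unknown $(\sqrt\Delta\,\varsigma\rho/(r^2+a^2))^{1/2}(\phi_0,\phi_1,\chi_{1'},-\chi_{0'})$. This identifies $\cH$ with $L^2(dr_*d\omega;\C^4)$. Put
\[
H_\leftarrow=\mathrm{Diag}(1,-1,-1,1)D_{r_*}-\eta,\qquad \eta=\Omega D_\varphi+\eta_0 .
\]
By the explicit form of $H$ given there, the coefficients of $H-H_\leftarrow$ are $O(e^{\kappa r_*})$ as $r_*\to-\infty$, locally uniformly away from the poles. Let $\cH^+$ be the subspace where the first and fourth components vanish. The only result of scattering theory that we import is the following.

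\begin{theorem}[\cite{HN,Da}; see {\cite[\S4.4]{Ha}}]\label{t:scat}
The spectrum of $H$ is purely absolutely continuous. There is a selfadjoint operator $P^-$ commuting with $H$, with $\|P^-\|\le1$ and $\ker P^-=\{0\}$, such that
\[
J(P^-)=\mathop{\mathrm{s\text{-}lim}}_{t\to-\infty}e^{-itH}J(r_*/t)e^{itH}
\]
for all continuous $J$ vanishing at infinity. The limit $W_\leftarrow=\mathop{\mathrm{s\text{-}lim}}_{t\to-\infty}e^{-itH}e^{itH_\leftarrow}$ exists on $\cH^+$ and is unitary from $\cH^+$ onto $\Ran\one_{\R^+}(P^-)$.
\end{theorem}

By axial symmetry, $(H+\eta)W_\leftarrow=W_\leftarrow(-D_{r_*})$. We write $\cH_\infty=\Ran\one_{\R^-}(P^-)$. By (\ref{e:j}),
\begin{equation}\label{e:escape}
\one_{r\le R}\,j_{-s}f\to0\quad\text{as } s\to\infty,\ \text{ for all }f\in\cH_\infty,\ R>0 .
\end{equation}

\section{Dirac quantum fields}\label{s:quantum}

\subsection{Fields and states}
Let $\Psi(u)$, $u\in L^2(\Sigma)$, generate the CAR algebra, with $\Psi$ antilinear and $\Psi^*(u)\Psi(u')+\Psi(u')\Psi^*(u)=\langle u,u'\rangle$. As in \cite[\S5.2]{Ha} we put
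\[
S_{col}\Phi=\int U(0,t)\Phi(t)\,dt,\qquad \Psi_{col}(\Phi)=\Psi(S_{col}\Phi).
\]
Any state $\omega_{col}$ has a two-point operator $0\le\cC\le1$, defined by $\omega_{col}(\Psi^*(u)\Psi(u'))=\langle\cC u,u'\rangle$. We assume:
\begin{itemize}
\item[(S1)] $\one_K\big(\cC-\one_{[0,\infty)}(H(0))\big)\one_K$ is compact for every compact $K\subset\Sigma$.
\item[(S2)] There is a continuous function $n_\infty:\R\setminus[-m,m]\to[0,1]$, extended by $0$, such that the operator $\chi(H(0))\big(\cC-n_\infty(H(0))\big)\chi(H(0))$ is compact for every $\chi\in C_0^\infty(\R\setminus[-m,m])$.
\end{itemize}
Condition (S1) fixes only the leading singularity of the two-point function, and is a weak substitute for the Hadamard condition. Condition (S2) describes the medium far from the star. Both hold for the vacuum $\cC=\one_{[0,\infty)}(H(0))$, for the thermal states of $H(0)$, and for compact perturbations of these.

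\subsection{The Hawking effect}
Fix $\zeta\in C_0^\infty((r_0,\infty))$ equal to $1$ near $r_+$. We let $D_r$ act on $L^2(\R^3)$ through the isometry $u\mapsto ru$ into $L^2(\R_r\times S^2)$.

\begin{theorem}[Hawking effect]\label{t:main}
Assume (A1)--(A3), (B), (S1) and (S2). Let $\Phi_j\in C_0^\infty(\cM_{BH};\C^4)$ and $\psi_j=S\Phi_j$.

(i) Both limits below exist, and
\begin{align}
\lim_{T\to\infty}\omega_{col}\big(\Psi^*_{col}(\Phi_1^T)\Psi_{col}(\Phi_2^T)\big)
&=\lim_{s\to\infty}\big\langle\one_{\R^-}(D_r)\zeta\psi_1(-s),\zeta\psi_2(-s)\big\rangle\nonumber\\
&\quad+\big\langle n_\infty(H)\one_{\R^-}(P^-)(\psi_1)_I,(\psi_2)_I\big\rangle.\label{e:main}
\end{align}

(ii) If the $\Phi_j$ are supported in $r>r_+$, the right hand side equals that of (\ref{e:intro}).

(iii) Suppose that $\omega_{col}$ is gauge invariant and quasi-free, or that $n_\infty$ takes only the values $0$ and $1$. Then all $n$-point functions converge to those of the gauge invariant quasi-free state with two-point function (\ref{e:main}).
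\end{theorem}

The right hand side of (\ref{e:main}) depends only on the final black hole and on $n_\infty$. Near the horizon the Kruskal coordinate $U$ is a smooth positive multiple of $-(r-r_+)e^{-\kappa t}$. So the first term selects one sign of the frequency with respect to $U$ in the distant past. This is the prescription which defines the Unruh state in \cite{GHW}, and we take (\ref{e:main}) with $n_\infty=\one_{\R^+}$ as its definition.

\begin{remark}
In Remark \ref{r:mirror}, $H(0)$ is the hamiltonian $H_0$ of \cite{Ha}. An axisymmetric mirror may also start inside the ergosphere. One then adds to $Y$ a compactly supported axisymmetric multiple of $\partial_\varphi$, which makes it timelike at $t=0$. On each eigenspace of the angular momentum, $H(0)-H_0$ is bounded and compactly supported, so the vacuum of $H_0$ satisfies (S1), (S2) there. These eigenspaces are invariant, and the theorem applies to each of them.
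\end{remark}

\begin{remark}\label{r:extremal}
The hypothesis $a^2+Q^2<M^2$ cannot be dropped. For some extreme Kerr black holes $H$ has a normalized eigenvector $f$ \cite{Sc}. Then $j_tf$ is a phase times $j_0f$, so $\|j_0f\|=1$ by (\ref{e:j}). Suppose that the space-time is exactly extreme Kerr for $t\ge t_1$, $r>r_0$, and put $w=U(0,t_1)j_0f$. For $\Phi$ supported in block $I$ and large $T$, the vector $S_{col}\Phi^T=U(0,t_1)j_{t_1-T}S\Phi$ is within $\|S\Phi-f\|$ of a phase times $w$. This distance can be made arbitrarily small. A finite rank change of $\cC$ preserves (S1), (S2) and gives $\langle\cC w,w\rangle$ any value in $[0,1]$. So the late time behaviour depends on the initial state.
\end{remark}

\section{Additional scattering results}\label{s:scat}

This section concerns the exact Kerr-Newman space-time. We put $y=r-r_+$.

\subsection{The thermal factor}
\begin{proposition}\label{p:thermal}
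Let $f\in\Ran\one_{\R^+}(P^-)$. As $s\to\infty$, we have $\one_{y\ge\epsilon}\,j_{-s}f\to0$ for every $\epsilon>0$, and
\[
\|\one_{\R^-}(D_r)j_{-s}f\|^2\to\langle(1+e^{-\sigma(H+\eta)})^{-1}f,f\rangle .
\]
\end{proposition}
\begin{proof}
By density we may take $f=W_\leftarrow G$, with $G\in\cH^+$ smooth and compactly supported away from the poles. Let
\[
\psi^0(t_b)=e^{it_bH_\leftarrow}G=e^{-i\eta_0t_b}\,G(r_*-t_b,\theta,\varphi_b-\Omega t_b),\qquad e=(\partial_{t_b}-iH)\psi^0 .
\]
Then $\|e(t')\|\le Ce^{\kappa t'}$ for $t'\le0$, and
\[
e^{it_bH}f-\psi^0(t_b)=-\int_{-\infty}^{t_b}e^{i(t_b-t')H}e(t')\,dt' .
\]
We restrict this identity to $\{t=-s\}$. The term with a given $t'$ is supported in the causal future of $\supp e(t')$, where $t\ge\min(t',2t')-C$. Its restriction has norm at most $\|e(t')\|$. Only $t'\le-s/2+C$ contributes, so $j_{-s}f-\psi^0|_{t=-s}=O(e^{-\kappa s/2})$.

We now express $\psi^0$ in the regular frame. We have $\varsigma-(r^2+a^2)=O(\Delta)$ and $2Mr-Q^2=r^2+a^2-\Delta$. Hence $(\Delta^{1/2}L,\Delta^{-1/2}N,\mathsf M)$ is a smooth tetrad up to $y=0$ in the coordinates (\ref{e:coord}), away from the poles. Passing to it multiplies $\phi_1$ and $\chi_{1'}$ by $\Delta^{-1/4}$. Removing the density weight gives another factor $\Delta^{-1/4}$. Up to smooth factors, the change of gauge multiplies by $e^{-i\eta_0r_*}$, and $e^{-i\eta_0t_b}e^{-i\eta_0r_*}$ is $e^{-i\eta_0t}$. Therefore, on $\{t=-s\}$ with $s$ large, $r$ times the regular components of $\psi^0$ equals
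\begin{equation}\label{e:profile}
e^{i\eta_0s}\,(\kappa y)^{-1/2}\,\mathsf m(y,\omega)\,G\big(\kappa^{-1}\ln y+s+c_1(y),\ \theta,\ \varphi+\Omega s+c_2(y)\big).
\end{equation}
Here $c_1,c_2$ and the $4\times2$ matrix $\mathsf m$ are smooth up to $y=0$ and do not depend on $s$, and $\mathsf m^*\mathsf m$ does not depend on $\varphi$. The support lies in $0<y\le Ce^{-\kappa s}$. This gives the first assertion, and allows us to set $y=0$ in $\mathsf m,c_1,c_2$ with an error $o(1)$. By (\ref{e:j}) the norm of (\ref{e:profile}) tends to $\|G\|$ for every $G$, so $\mathsf m^*\mathsf m=1$ at $y=0$.

The projection $\one_{\R^-}(D_y)$ commutes with dilations, with rotations and with $\mathsf m(0,\omega)$. It remains to compute its compression to $L^2(\R_+)$, which is the classical calculation (compare \cite{FH,Ba2,GHW}). The unitary map $G\mapsto(\kappa y)^{-1/2}G(\kappa^{-1}\ln y)$ sends the generalized eigenfunction $e^{-ikr_*}$ of $-D_{r_*}$ to a multiple of $y_+^{-1/2-ik/\kappa}$. The Fourier transform of the latter is $\Gamma(\frac12-\frac{ik}\kappa)(i\xi)^{-1/2+ik/\kappa}$. Its squared modulus is
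\[
\frac{\pi e^{\mp\pi k/\kappa}}{|\xi|\cosh(\pi k/\kappa)}\qquad\text{for }\pm\xi>0 .
\]
By the Plancherel formula for the Mellin transform, the compression is multiplication by $(1+e^{-2\pi k/\kappa})^{-1}$. Finally, $W_\leftarrow$ intertwines $-D_{r_*}$ with $H+\eta$.
\end{proof}

\subsection{Splitting of a solution}
Let $|\xi_\omega|^2=\xi_\theta^2+\xi_\varphi^2/\sin^2\theta$, and put
\[
w=y^2+|\xi_\omega|^2/\xi_r^2,\qquad \mathcal R_\pm=\{w=0,\ \pm\xi_r<0\}.
\]
By (\ref{e:dual}), the roots for $\xi=dr$ at $y=0$ are $p_-=0<p_+$. Thus on $\mathcal R_\pm$ we have $p_\pm=0$ and $\Ran\pi_\pm=\ker h$. Solving (\ref{e:dual}) near $\mathcal R_\pm$ gives
\begin{equation}\label{e:p}
p_\pm=-\kappa y\xi_r-\Omega\xi_\varphi+\xi_r\,O(w),
\end{equation}
where $O(w)$ is a smooth function of $(y,\omega,\xi_\omega/\xi_r)$ vanishing to second order at $w=0$.

\begin{proposition}\label{p:split}
Let $\Pi^\pm$ be pseudodifferential operators of order $0$, with kernels compactly supported in $r>r_0$. Suppose that $\Pi^\pm$ has essential support in $\{\pm\xi_r<0\}$ and principal symbol $\pi_\pm$ on $\mathcal R_\pm$. Let $\psi=S\Phi$, $u_s=\zeta\psi(-s)$ and $f=\one_{\R^-}(P^-)\psi_I$. Then, as $s\to\infty$,
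\[
\psi(-s)=u_s+j_{-s}f+o(1),\qquad u_s=\Pi^+u_s+\Pi^-u_s+o(1),\qquad \Pi^+u_s=\one_{\R^-}(D_r)u_s+o(1).
\]
\end{proposition}
\begin{proof}
For $r_0\le r<r_+$ the covector $dr$ is timelike, so $p_-(dr)\neq0$. Together with (\ref{e:p}), this gives $h(dr)\ge c|y|$ there. For very negative $t$, the quantity $I(t)=\int_{y<0}|y||\psi|^2dx$ thus satisfies
\[
I'(t)=\int_{y<0}\langle h(dr)\psi,\psi\rangle\,dx\ge cI(t).
\]
Hence $I(-s)\to0$. On $y>0$ we have $\psi(-s)=j_{-s}\psi_I$, and we apply (\ref{e:escape}) and Proposition \ref{p:thermal}. This gives the first relation and $yu_s\to0$. In particular $u_s\rightharpoonup0$.

The derivatives of $\psi$ along the two Killing fields are solutions of the same type. So $H_{KN}u_s$ and $D_\varphi u_s$ are bounded in $L^2$. Let $\mu$ be a matrix valued microlocal defect measure \cite{Ge} of a subsequence of $u_s$. Then $y\mu=0$, $\xi_\varphi\mu=0$ and $h\mu=0$. The matrix $h(\xi)$ is singular only if $\tau=0$ is a root of (\ref{e:dual}). For $y=\xi_\varphi=0$ this means $\xi_\omega=0$. So $\mu$ is carried by $\mathcal R_+\cup\mathcal R_-$ and has its range in $\ker h$. The principal symbol of $1-\Pi^+-\Pi^-$ annihilates it, which proves the second relation.

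Because of the essential support of $\Pi^\pm$, the Fourier transform of $\Pi^\pm u$ in $r$ decays rapidly on $\pm\xi_r\ge0$, together with its angular derivatives, uniformly for $\|u\|\le1$. Hence $\one_{\R^\pm}(D_r)\Pi^\pm$ is compact, and the third relation follows from the second.
\end{proof}

\section{Propagation of singularities near the horizon}\label{s:blue}

We return to $\cM_{col}$. Let $w_0>0$ be small, and let $0\le\chi_2\le1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $\lambda\ge1$ define
\[
b^\pm_\lambda=\chi_2(w/w_0)\big(1-\chi_2(|\xi_r|/\lambda)\big)\one_{\pm\xi_r<0},\qquad \Pi^\pm_\lambda(t)=\Op\big(b_\lambda^\pm\pi_\pm(t)\big).
\]
Here $\Op(b)=\zeta b^w\zeta$, and $w_0$ is so small that $\zeta=1$ near $\{y^2\le4w_0\}$. By (A2), $\Pi_\lambda^\pm(t)$ converges in norm as $t\to\infty$. The limits $\Pi^\pm_\lambda(\infty)$ satisfy the hypotheses of Proposition \ref{p:split}. The goal of this section is the following estimate, in which $\ell=\kappa^{-1}\ln16$.

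\begin{proposition}\label{p:blue}
There are $t_1$ and $C$ with the following property. For $\lambda\ge1$, $t\ge t_1+\ell$ and $u\in L^2(\Sigma)$, there is $u'$ with $\|u'\|\le C\|u\|$ and
\[
\big\|U(t_1,t)\Pi^\pm_\lambda(t)u-\Pi^\pm_{2^n\lambda}(t_1)u'\big\|\le C\lambda^{-1}\|u\|,\qquad n=\lfloor(t-t_1)/\ell\rfloor .
\]
\end{proposition}

We fix the sign and drop it from $p$, $\pi$, $b_\lambda$ and $\Pi_\lambda$.

\subsection{Study of the hamiltonian flow}
The characteristics of $\partial_tb=\{p,b\}$, followed backwards in time, are the hamiltonian flow lines of $p$. For the Kerr-Newman metric, (\ref{e:p}) and $\{\xi_\varphi,|\xi_\omega|^2\}=0$ give
\[
\{p,w\}=-2\kappa w+O(w^{3/2}),\qquad \{p,\ln|\xi_r|\}=\kappa+O(w^{1/2}).
\]
We fix $w_0$ small. By (A2) there is then $t_1$ such that, for the true symbol $p(t)$ and all $t\ge t_1$,
\[
\{p,w\}\le-\kappa w\ \text{ on }w_0\le w\le4w_0,\qquad \{p,\ln|\xi_r|\}\ge\kappa/2\ \text{ on }w\le4w_0 .
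\]
Consequently the backward flow preserves $\{w\le2w_0,\ |\xi_r|\ge\lambda\}$, which contains $\supp b_\lambda$. After a time at least $\ell$ it maps this set into $\{w\le w_0,\ |\xi_r|\ge4\lambda\}$, where $b_{2\lambda}=1$.

\begin{lemma}\label{l:step}
If $t'\ge t_1$ and $\ell\le t-t'\le2\ell$, then $\|(1-\Pi_{2\lambda}(t'))U(t',t)\Pi_\lambda(t)\|\le C/\lambda$, with $C$ independent of $t,t',\lambda$.
\end{lemma}
\begin{proof}
This is Egorov's theorem for systems, and we check its uniformity. Let $b$ solve $\partial_tb=\{p,b\}$ on $[t',t]$ with $b(t)=b_\lambda$. By (A2), $b$ is bounded in $S^0$. It is supported in $|\xi_r|\ge\lambda$, so $\lambda b$ is bounded in $S^1$. All remainders of order $-1$ below are linear in $b$, and are therefore $O(1/\lambda)$ in norm.

The symbol of order $0$ of $\partial_t\Op(b\pi)-i[H(t),\Op(b\pi)]$ is
\[
e=\partial_t(b\pi)-\tfrac12\big(\{h,b\pi\}-\{b\pi,h\}\big)-ib[h^0,\pi].
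\]
Write $h=p'+(p-p')\pi$, where $p'$ is the other eigenvalue. The terms containing $\{\pi,\pi\}$ cancel, and the other terms containing a derivative of $\pi$ are off-diagonal. The diagonal part of $e$ is thus $(\partial_tb-\{p,b\})\pi=0$. Since $|p-p'|\gtrsim|\xi|$, we can solve $i[h,c]=e$ with $c$ bounded in $S^{-1}$ and supported in $\supp b$.

The operator $B=\Op(b\pi+c)$ satisfies $\partial_tB-i[H,B]=O(1/\lambda)$. By the Duhamel formula,
\[
U(t',t)\Pi_\lambda(t)=\Op\big(b(t')\pi(t')\big)U(t',t)+O(1/\lambda).
\]
The lemma follows because $(1-b_{2\lambda}\pi)b\pi=0$ at time $t'$.
\end{proof}

\subsection{Proof of Proposition \ref{p:blue}}
Divide $[t_1,t]$ into $n$ equal parts $t=\tau_0>\dots>\tau_n=t_1$. Their length lies in $[\ell,2\ell]$. Put
\[
\Pi_k=\Pi_{2^k\lambda}(\tau_k),\qquad u_0=u,\qquad u_{k+1}=U(\tau_{k+1},\tau_k)\Pi_ku_k .
\]
Lemma \ref{l:step} gives
\begin{equation}\label{e:iter}
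\|u_{k+1}-\Pi_{k+1}u_{k+1}\|\le C2^{-k}\lambda^{-1}\|u_k\|.
\end{equation}
As $U$ is unitary, $\|u_{k+2}\|\le\|u_{k+1}\|+C2^{-k}\|u_k\|$. So $\sup_k\|u_k\|\le C\|u\|$. Summing (\ref{e:iter}) over $k$ proves the proposition with $u'=u_n$. \qed

\section{Propagation through the collapse}\label{s:collapse}

In this section $t_1$ is fixed, and we prove:

\begin{proposition}\label{p:collapse}
Let $u_n$ be bounded in $L^2(\Sigma)$, let $\lambda_n\to\infty$, and put $\psi_n^\pm=U(0,t_1)\Pi^\pm_{\lambda_n}(t_1)u_n$. Then $(1-\cC)\psi_n^+\to0$ and $\cC\psi_n^-\to0$.
\end{proposition}

All solutions involved are supported in a fixed compact set, so we may use Lemma \ref{l:straight}. Call a sequence \emph{singular} if it tends weakly to zero in $L^2$ and is supported in a fixed compact set. Let $\mathsf H$ be a selfadjoint operator with domain in $H^1$. By Rellich's theorem,
\begin{equation}\label{e:LC}
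\chi(\mathsf H)v_n\to0\quad\text{if $v_n$ is singular and $\chi$ is a bounded Borel function vanishing at infinity.}
\end{equation}
As a smooth substitute for the sign function we use
\[
F(E)=\frac2\pi\arctan E=\frac1\pi\int_{|\mu|\ge1}(E-i\mu)^{-1}d\mu ,
\]
where the integral is taken symmetrically.

\subsection{An adiabatic lemma}
\begin{lemma}\label{l:adiab}
Let $v_n(t)$ solve $\partial_tv_n=i\tilde H(t)v_n$ on $[0,t_1]$, and suppose that $v_n(t)$ is singular for every $t$. Then
\[
\langle F(\tilde H(t_1))v_n(t_1),v_n(t_1)\rangle-\langle F(\tilde H(0))v_n(0),v_n(0)\rangle\to0 .
\]
\end{lemma}
\begin{proof}
Write $F=F(\tilde H(t))$ and $R=(\tilde H(t)-i\mu)^{-1}$. A dot denotes $\partial_t$, and all $\mu$-integrals are over $|\mu|\ge1$.

We first show that $F$ is smooth in norm. Let $\Lambda=\langle\tilde H(0)\rangle$. By symmetry and interpolation, the operators $\Lambda^{-1/2}(\partial_t^k\tilde H)\Lambda^{-1/2}$ are bounded, and the norms $\|\Lambda^{1/2}u\|$ and $\|\langle\tilde H(t)\rangle^{1/2}u\|$ are uniformly equivalent. The spectral theorem then gives
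\[
\|\Lambda^{1/2}R\Lambda^{1/2}\|\le C,\qquad \int\|\Lambda^{1/2}Ru\|^2d\mu\le C\|u\|^2 .
\]
For $k\ge1$, $\partial_t^kR$ is a sum of products $R(\partial_t^{k_1}\tilde H)R\cdots(\partial_t^{k_l}\tilde H)R$. Hence $\int|\langle\partial_t^kR\,u,u'\rangle|d\mu\le C_k\|u\|\|u'\|$. All weak derivatives of $F$ are thus uniformly bounded, and $F$ is smooth in norm.

The difference in the statement equals $\int_0^{t_1}\langle\dot Fv_n,v_n\rangle dt$. Put $Y=\frac12\dot FF$. Then
\[
[Y,F]=\dot F+\tfrac12\Big(\dot F(F^2-1)+(F^2-1)\dot F-F\,\partial_t(F^2)\Big).
\]
For compact $K$, the operator $(F^2-1)\one_K$ is compact by (\ref{e:LC}). So is its norm derivative $\partial_t(F^2)\one_K$. By dominated convergence, we may therefore replace $\dot F$ by $[Y,F]$ in the integral, with an error $o(1)$.

Now let $X=\frac1\pi\int RYR\,d\mu$. Since $[\tilde H,RYR]=YR-RY$, we have $[\tilde H,X]=[Y,F]$. Hence
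\[
i\int_0^{t_1}\langle[Y,F]v_n,v_n\rangle\,dt=\int_0^{t_1}\langle\dot Xv_n,v_n\rangle\,dt-\Big[\langle Xv_n,v_n\rangle\Big]_0^{t_1}.
\]
We have $\dot R=-R(\partial_t\tilde H)R$, and $R\,\partial_t\tilde H$ and $(\partial_t\tilde H)R$ are uniformly bounded. So both $X$ and $\dot X$ have the form $\int Z_\mu R\,d\mu$ with $\|Z_\mu\|\le C/|\mu|$. By (\ref{e:LC}), $Rv_n\to0$ for each $t$ and $\mu$. By dominated convergence the right hand side tends to zero.
\end{proof}

\subsection{Proof of Proposition \ref{p:collapse}}
Let $v_n=\Pi^\pm_{\lambda_n}(t_1)u_n$ and $\hat H=\cU(t_1)^{-1}\tilde H(t_1)\cU(t_1)$. The sequence $v_n$ is singular. If $\Pi=\Op\big((1-\chi_2(|\xi|))\pi_\pm(t_1)\big)$, then $v_n-\Pi v_n\to0$.

Choose a scalar, selfadjoint, elliptic operator $\Lambda\ge1$ of order one on $\R^3$, whose principal symbol is $\pm\hat p_\pm$ over $\supp\zeta$. By Lemma \ref{l:straight}(ii), $B=\pm\hat H\Pi-\Pi\Lambda$ is bounded. Let $P=\one_{(-\infty,0]}(\pm\hat H)$. Integrating the derivative of $e^{\pm s\hat H}P\Pi e^{-s\Lambda}$ gives
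\[
P\Pi=-\int_0^\infty e^{\pm s\hat H}PBe^{-s\Lambda}ds .
\]
By (\ref{e:LC}) and dominated convergence, $P\Pi v_n\to0$. So $Pv_n\to0$, and (\ref{e:LC}) gives
\[
\langle F(\hat H)v_n,v_n\rangle=\pm\|v_n\|^2+o(1).
\]

The sequence $\cU(t)U(t,t_1)v_n$ is singular for every $t$. Lemma \ref{l:adiab} therefore yields
\[
\langle F(\tilde H(0))\psi_n^\pm,\psi_n^\pm\rangle=\pm\|\psi_n^\pm\|^2+o(1).
\]
Since $\tilde H(0)-H(0)$ is bounded, the resolvent identity and (\ref{e:LC}) allow us to replace $\tilde H(0)$ by $H(0)$. By (\ref{e:LC}) and (S1) we may then replace $F(H(0))$ by $2\cC-1$. Thus $\langle(1-\cC)\psi_n^+,\psi^+_n\rangle\to0$ and $\langle\cC\psi_n^-,\psi_n^-\rangle\to0$. As $0\le\cC\le1$, the proposition follows. \qed

\section{The term at infinity}\label{s:far}

For $f\in\cH_\infty$ put $\psi[f]=U(0,T-s_0)j_{-s_0}f$. We write $Z\approx Z'$ if $\lim_{s_0\to\infty}\limsup_{T\to\infty}\|Z-Z'\|=0$. This section is devoted to the following result.

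\begin{proposition}\label{p:far}
For $f\in\cH_\infty$ we have $\langle\cC\psi[f],\psi[f]\rangle\approx\langle n_\infty(H)f,f\rangle$.
\end{proposition}

\subsection{Propagation observables}
For $\vartheta\in C_0^\infty(\R^3\setminus\{0\})$ let $\vartheta_s=\vartheta(x/s)$. For large $s$, multiplication by $\vartheta_s$ acts between any two of the spaces $\cH$, $L^2(\Sigma)$ and $L^2(\R^3)$. Let $H^\sharp$ be $H$ or $H(0)$. By (\ref{e:V}), $H^\sharp\vartheta_s-\vartheta_sH_\infty=O(1/s)$ from $H^1$ to $L^2$. The resolvent identity and the Stone-Weierstrass theorem give
\begin{equation}\label{e:inter}
\|\chi(H^\sharp)\vartheta_s-\vartheta_s\chi(H_\infty)\|\to0\qquad(s\to\infty)
\end{equation}
for continuous $\chi$ vanishing at infinity. With Theorem \ref{t:scat}, it follows that the spectral measure of any $f\in\cH_\infty$ is carried by $\R\setminus[-m,m]$.

Fix a sign. Let $E(\xi)=\pm\sqrt{\xi^2+m^2}$ and $\fv=\nabla E$, and let $\pi(\xi)$ be the corresponding eigenprojection of $h_\infty(\xi)$. For a symbol $c(X,\xi)$ with compact support in $\{X\ne0,\ \xi\ne0\}$ put
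\[
\Op_s(c)=\vartheta_s\,c^w(x/s,D)\,\vartheta_s ,
\]
where $\vartheta=1$ near the $X$-projection of $\supp c$. This is a semiclassical calculus with parameter $1/s$, and changing $\vartheta$ causes an error $O(s^{-\infty})$.

Let $\psi(s)$ be either $e^{-isH}f$ or a solution of $\partial_s\psi=-iH(T-s)\psi$, with $\|\psi\|\le1$. For a real scalar symbol $b$ put
\[
B_s=\Op_s(b\pi),\qquad\langle b\rangle_s=\langle B_s\psi(s),\psi(s)\rangle,\qquad \mathcal Tb=(\fv-X)\cdot\partial_Xb .
\]

\begin{lemma}\label{l:heis}
The following holds for large $s$, uniformly in $T$ and $\psi$.

(i) There is a function $\beta(s)=\langle b\rangle_s+O(1/s)$ with
\[
\beta'=s^{-1}\langle\mathcal Tb\rangle_s-2\,\mathrm{Im}\langle VB_s\psi,\psi\rangle+O(s^{-2}).
\]

(ii) Suppose that, for $s$ in some interval, $|\partial v|\le Cs^{-1-\delta}$ whenever $x/s$ lies in a fixed neighbourhood of $\supp\vartheta$. Then on this interval there is a function $\beta(s)=\langle b\rangle_s+O(1/s)$ with
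\[
\beta'=s^{-1}\langle\mathcal Tb\rangle_s+O(s^{-1-\delta}).
\]
\end{lemma}
\begin{proof}
The derivative of $\langle B_s\psi,\psi\rangle$ is the expectation of $\mathbf DB_s=\partial_sB_s+i[H_\infty+V,B_s]$. Since $\pi\alpha^j\pi=\fv_j\pi$, we have
\[
\partial_sB_s+i[H_\infty,B_s]=s^{-1}\Op_s\big((\mathcal Tb)\pi+e\big)+O(s^{-\infty}),
\]
with $e$ off-diagonal. For any off-diagonal symbol $e$ we can solve $i[h_\infty,c]=e$ with $\supp c\subset\supp e$, because the eigenvalues of $h_\infty$ are distinct for $\xi\ne0$. By (\ref{e:V}), $V\Op_s(c)=O(1/s)$, and by taking adjoints $\Op_s(c)V=O(1/s)$. So
\[
\mathbf D\big(s^{-1}\Op_s(c)\big)=s^{-1}\Op_s(e)+O(s^{-2}).
\]
Subtracting the real part of the expectation of $s^{-1}\Op_s(c)$ from $\langle b\rangle_s$ proves (i).

For (ii), write $V$ as a finite sum of terms $\phi\,\mathsf L(D)$. Here $\phi(s,x)$ is scalar, and $\mathsf L(\xi)$ is a constant matrix times $1$ or $\xi_j$. After cutting off $\phi$ outside $\supp\vartheta_s$, we have $|\phi|\le C/s$ and $|\partial\phi|\le Cs^{-1-\delta}$ everywhere. The kernels of $B_s$ and $B_s\mathsf L(D)$ are $O(\langle x-x'\rangle^{-\infty})$. By Schur's test, their commutators with $\phi$ are $O(s^{-1-\delta})$. Hence
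\[
i[\phi\mathsf L(D),B_s]=\phi\,\Op_s(e)+O(s^{-1-\delta}),\qquad e=ib[\mathsf L,\pi].
\]
This $e$ is again off-diagonal. With $c$ as before, $\mathbf D(\phi\Op_s(c))=\phi\Op_s(e)+O(s^{-1-\delta})$ and $\phi\Op_s(c)=O(1/s)$. Subtracting these correctors as well proves (ii).
\end{proof}

Let $I\subset\{\pm E>m\}$ be a compact interval. We use symbols of the form
\begin{equation}\label{e:b}
b=\chi(E(\xi))\,J\big(|X-\fv(\xi)|^2\big).
\end{equation}
Here $\chi\in C_0^\infty(\{\pm E>m\})$ satisfies $0\le\chi\le1$ and $\chi=1$ near $I$. The function $J\geq 0$ is nonincreasing, equals $1$ near $0$, and vanishes early enough that $X\ne0$ on $\supp b$. Note that
\[
\mathcal Tb=-2|X-\fv|^2J'\chi\ge0 .
\]

\begin{lemma}\label{l:loc}
If $f\in\cH_\infty$ has spectral support in $I$, and $b$ is as in (\ref{e:b}), then $(1-B_s)e^{-isH}f\to0$.
\end{lemma}
\begin{proof}
By density we may assume $f=\one_{[-1,-\epsilon]}(P^-)f$. Let $\psi(s)=e^{-isH}f$. Choose $0\le\tilde\vartheta\le1$ in $C_0^\infty(\R^3\setminus\{0\})$, equal to $1$ near $\{\epsilon\le|X|\le1\}$. By Theorem \ref{t:scat}, $\Op_s(c)\psi\to0$ whenever $c$ vanishes near this shell.

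For $b_1=|X-\fv|^2\,\tilde\vartheta(X)\chi(E)$ we thus have $\langle\mathcal Tb_1\rangle_s=-2\langle b_1\rangle_s+o(1)$. Lemma \ref{l:heis}(ii) applies for all large $s$ and gives $(s^2\beta)'=o(s)$. So $\langle b_1\rangle_s\to0$. Since $|\tilde\vartheta\chi(1-J)|^2\le Cb_1$, the G\aa rding inequality gives $\Op_s(\tilde\vartheta\chi(1-J)\pi)\psi\to0$. By (\ref{e:inter}),
\[
\psi=\tilde\vartheta_s\chi(H)\psi+o(1)=\Op_s(\tilde\vartheta\chi\pi)\psi+o(1)=\Op_s(\tilde\vartheta b\pi)\psi+o(1)=B_s\psi+o(1).\qedhere
\]
\end{proof}

\subsection{Crossing the radiation zone}
\begin{lemma}\label{l:energy}
Let $f\in\cH_\infty$ have spectral support in $I$, and let $\chi_0\in C_0^\infty(\R\setminus[-m,m])$ equal $1$ near $I$. Then $\chi_0(H(0))\psi[f]\approx\psi[f]$, and $\mathcal K\psi[f]\approx0$ for every compact operator $\mathcal K$.
\end{lemma}
\begin{proof}
Assume $\|f\|\le1$. Divide $I$ into $N$ equal intervals $I_k$, with $N$ large, and put $f_k=\one_{I_k}(H)f$. In this proof the constants $C$ do not depend on $N$, while the terms $O(\cdot)$ may.

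For each $k$ take $b$ as in (\ref{e:b}) for the interval $I_k$, with $\chi$ supported within $1/N$ of $I_k$ and $J=0$ on $[N^{-2},\infty)$. Let $c_k\in(0,1]$ be the value of $|\fv|$ at the centre of $I_k$. We can choose $\vartheta$ so that a neighbourhood of its support lies in the shell $\{||X|-c_k|\le C/N\}$.

At time $t=T-s$, a point with $x/s$ in this shell satisfies $|t-r|\ge r/N$, unless $s$ belongs to a window
\[
\mathcal W=\{s;\ |T-(1+c_k)s|\le C's/N\},\qquad \int_{\mathcal W}\frac{ds}s\le\frac CN .
\]
Let $\psi(s)=U(T-s,T-s_0)j_{-s_0}f_k$ for $s_0\le s\le T$, and put
\[
L(s)=\|\psi\|^2-\langle b\rangle_s .
\]
By Lemma \ref{l:loc} and (\ref{e:j}), $L(s_0)\to0$ as $s_0\to\infty$. Since $0\le b\le1$ and $\mathcal Tb\ge0$, the G\aa rding inequality gives
\[
\|(1-B_s)\psi\|^2\le L(s)+O(1/s),\qquad \langle\mathcal Tb\rangle_s\ge-O(1/s).
\]
Before and after $\mathcal W$, (\ref{e:V}) allows us to use Lemma \ref{l:heis}(ii). So $L$ increases there by at most $O(s_0^{-\delta})$.

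In $\mathcal W$ we use Lemma \ref{l:heis}(i). For large $s$ we have $\|VB_s\|\le C/s$, with $C$ independent of $N$, because $\sup b\le1$ and $|\xi|$, $1/|X|$ are bounded on $\supp b$ in terms of $I$ alone. As $V$ is symmetric,
\[
|\mathrm{Im}\langle VB_s\psi,\psi\rangle|=|\mathrm{Im}\langle VB_s\psi,(1-B_s)\psi\rangle|\le\frac Cs\|f_k\|\,\|(1-B_s)\psi\| .
\]
Altogether, $d=\sup_{s_0\le s\le T}\|(1-B_s)\psi(s)\|$ satisfies
\[
d^2\le o(1)+\frac CN\|f_k\|\,d
\]
as $s_0\to\infty$, uniformly in $T$. Hence $\|(1-B_T)\psi[f_k]\|\le C\|f_k\|/N+o(1)$.

As $T\to\infty$, $(1-\chi_0(H(0)))B_T\to0$ in norm by (\ref{e:inter}). Also $\mathcal KB_T\to0$ in norm, because $B_T^*\to0$ strongly. Finally $\sum_k\|f_k\|/N\le N^{-1/2}$. Summing over $k$ and letting $N\to\infty$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:far}}
Let $\epsilon>0$. The spectral measure of $f$ is absolutely continuous and carried by $\R\setminus[-m,m]$. Up to an error $\epsilon$ in norm, we may therefore assume that $f$ is a finite sum of vectors $f_l\in\cH_\infty$ with spectral supports in disjoint compact intervals $I_l\subset\R\setminus[-m,m]$. We may also assume that there are cut-offs $\chi_l\in C_0^\infty(\R\setminus[-m,m])$ with disjoint supports, equal to $1$ near $I_l$, such that $n_\infty$ oscillates by at most $\epsilon$ on $\supp\chi_l$.

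By Lemma \ref{l:energy}, $\psi[f_l]\approx\chi_l(H(0))\psi[f_l]$. By (S2) and the second assertion of that lemma,
\[
\langle\cC\psi[f],\psi[f]\rangle\approx\sum_l\big\langle n_\infty(H(0))\chi_l(H(0))\psi[f_l],\chi_l(H(0))\psi[f_l]\big\rangle .
\]
By (\ref{e:j}), $\|\psi[f_l]\|\approx\|f_l\|$. So the sum is asymptotically within $C\epsilon$ of $\langle n_\infty(H)f,f\rangle$. As $\epsilon$ is arbitrary, the proposition follows. \qed

\section{Proof of the main theorem}\label{s:proof}

\subsection{The two-point function}
By polarization it suffices to take $\Phi_1=\Phi_2=\Phi$. Let $\psi=S\Phi$ and $\psi_T=S_{col}\Phi^T$, and let $u_s$ and $f$ be as in Proposition \ref{p:split}.

Fix $s$ such that $t>-s$ on $\supp\Phi$. The function $\int_t^\infty U_{KN}(t,t')\Phi(t')dt'$ is smooth, and has compact support in $\{t\ge-s,\ r>r_0\}$. By (A2), its translate by $T$ solves the corresponding equation on $\cM_{col}$ with an error which tends to zero in $L^1_tL^2_x$. Hence
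\[
\psi_T-U(0,T-s)\psi(-s)\to0\qquad(T\to\infty).
\]
For $\lambda\ge1$ put
\[
\psi^\pm=U(0,T-s)\Pi^\pm_\lambda(\infty)u_s,\qquad \psi^\infty=U(0,T-s)j_{-s}f .
\]
We use the notation $\approx$ of Section \ref{s:far}, with $s_0=s$. Proposition \ref{p:split} gives
\begin{equation}\label{e:dec}
\psi_T\approx\psi^++\psi^-+\psi^\infty .
\end{equation}
Since $\Pi^\pm_\lambda(T-s)\to\Pi^\pm_\lambda(\infty)$ in norm, we can apply Proposition \ref{p:blue} with $t=T-s$, and then Proposition \ref{p:collapse}. We obtain, uniformly in large $s$,
\begin{equation}\label{e:sign}
\limsup_{T\to\infty}\big(\|(1-\cC)\psi^+\|+\|\cC\psi^-\|\big)\le C/\lambda .
\end{equation}
By unitarity, Proposition \ref{p:split} and (\ref{e:escape}), the three vectors in (\ref{e:dec}) are asymptotically orthogonal, and $\|\psi^+\|\approx\|\one_{\R^-}(D_r)u_s\|$. We expand $\langle\cC\psi_T,\psi_T\rangle$ using (\ref{e:dec}) and (\ref{e:sign}), and apply Proposition \ref{p:far} to $\psi^\infty$. This gives
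\[
\limsup_{s\to\infty}\limsup_{T\to\infty}\Big|\langle\cC\psi_T,\psi_T\rangle-\|\one_{\R^-}(D_r)u_s\|^2-\langle n_\infty(H)f,f\rangle\Big|\le C/\lambda .
\]
The left hand side does not depend on $\lambda$, so it vanishes. The first term inside the modulus depends only on $T$, and the second only on $s$. By the Cauchy criterion both converge, which proves (i).

If $\Phi$ is supported in $r>r_+$, then $\psi(-s)=j_{-s}\psi_I$ for large $s$. So $u_s=j_{-s}\one_{\R^+}(P^-)\psi_I+o(1)$, and Proposition \ref{p:thermal} gives (ii), hence Theorem \ref{t:intro}.

\subsection{The $n$-point functions}
For a gauge invariant quasi-free state, (iii) follows from (i). Suppose now that $n_\infty$ takes only the values $0$ and $1$, and write $f=n_\infty(H)f+(1-n_\infty(H))f$. By Proposition \ref{p:far}, the two corresponding parts of $\psi^\infty$ are asymptotically annihilated by $1-\cC$ and by $\cC$ respectively. With (\ref{e:dec}) and (\ref{e:sign}) this gives $(\cC-\cC^2)\psi_T\to0$. Thus $(\cC-P)\psi_T\to0$, where $P=\one_{[1/2,1]}(\cC)$.

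Let $\Omega_{col}$ be the GNS vector of $\omega_{col}$. Then
\begin{align*}
\|\Psi((1-P)\psi_T)\Omega_{col}\|^2&=\langle\cC(1-P)\psi_T,\psi_T\rangle\to0,\\
\|\Psi^*(P\psi_T)\Omega_{col}\|^2&=\langle(1-\cC)P\psi_T,\psi_T\rangle\to0 .
\end{align*}
In any monomial of the fields, split each argument by $P$. Use the anticommutation relations to move these two kinds of factors to the right and their adjoints to the left. All factors are uniformly bounded, so only the fully contracted terms survive in the limit. They give Wick's formula for the two-point function $\lim_T\langle PS_{col}\Phi_1^T,S_{col}\Phi_2^T\rangle$, which is (\ref{e:main}). This proves (iii). \qed

\end{document}
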